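\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\orbQ}{\mathcal{Q}}
\newcommand{\del}{\partial}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\wt}{\widetilde}
\newcommand{\bn}{\mathbf{n}}

\title{Hidden Symmetries of Knot Complements of Bounded Volume}
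\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chesebro, DeBlois, and Mondal conjectured that only finitely many hyperbolic knot complements with hidden symmetries have volume below any given bound. We disprove this conjecture by constructing a hyperbolic link with infinitely many Dehn fillings that are knot complements with hidden symmetries.

We also show that the volumes of knot complements with hidden symmetries form a set of order type $\omega^\omega$, the same as for all hyperbolic 3-manifolds. The examples come from homotopically essential links in an orbifold covered by the figure-8 knot complement whose preimages in the 3-sphere are unlinks.
\end{abstract}

\maketitle

\section{Introduction}

A \define{hidden symmetry} of a finite volume hyperbolic 3-manifold $M$ is an isometry between finite covers of $M$ that is not a lift of an isometry of $M$. Neumann and Reid \cite{NR92} showed that a hyperbolic knot complement has hidden symmetries exactly when it covers an orbifold with a rigid cusp. For three decades the only examples were the figure-8 knot and the two dodecahedral knots \cite{AR92}. DeBlois, Gharagozlou, and Hoffman \cite{DGH25} then found four more. Sporadic examples leave room for the expectation that hidden symmetries cannot persist in a family of Dehn fillings, which Chesebro, DeBlois, and Mondal formulated as follows:

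\begin{conj}[\cite{CDM}]\label{conj:CDM}
For every $R>0$, only finitely many hyperbolic knot complements of volume less than $R$ have hidden symmetries.
\end{conj}

By work of J{\o}rgensen and Thurston, the manifolds of volume less than $R$ are Dehn fillings of finitely many ancestors, so the conjecture can be tested one ancestor at a time. It has been verified for many two-component links \cite{CDM}, for fully augmented links (FALs) \cite{HMW}, and for two-bridge links \cite{CDHMMW}. The last of these papers also shows that the figure-8 knot is the only example of volume less than $6v_0$, where $v_0$ is the volume of the regular ideal tetrahedron. See \cite{Mon1,Mon2} for further work in this direction.

Our starting point is the argument of Hoffman, Millichap, and Worden for FALs \cite{HMW}, which has two steps. First, they use the thick/thin decomposition to show that if a long filling covers an orbifold, then the ancestor link complement covers a corresponding orbifold. Second, they study the crossing disks, which are disks punctured twice by the knot. An order 3 rotation of the cusp forces the lifts of these disks to meet a horosphere in three families of lines, and they show that this pattern is incompatible with the polyhedra of an FAL.

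We run this argument in the opposite direction. We find a topological version of the same three-family pattern around a crossing disk of the figure-8 knot. We use it to build an ancestor link whose complement covers an orbifold with a rigid cusp, and then we pass this cover to long fillings.

\begin{thm}\label{thm:main}
There is a hyperbolic link $L=K\sqcup U_1\sqcup\dots\sqcup U_r$ in $\Sph^3$, with $r\ge1$ and $U_1\sqcup\dots\sqcup U_r$ an unlink, and there are non-zero integers $d_1,\dots,d_r$, with the following property. Let $K_n\subset\Sph^3$ be the knot obtained from $K$ by $\frac{1}{nd_j}$ surgery on each $U_j$. Then for all sufficiently large $|n|$, the complement $\Sph^3\setminus K_n$ is hyperbolic and has hidden symmetries.
\end{thm}

The volumes of these knot complements are less than $vol(\Sph^3\setminus L)$ and converge to it, so infinitely many of them are distinct.

\begin{cor}
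Conjecture \ref{conj:CDM} is false.
\end{cor}

The construction allows any number of independent twisting parameters. The volumes of all hyperbolic 3-manifolds form a well-ordered set of type $\omega^\omega$ \cite{Thu78}, so the next theorem says that the conjecture fails as badly as possible in terms of order type.

\begin{thm}\label{thm:order_type}
The set of volumes of hyperbolic knot complements with hidden symmetries has order type $\omega^\omega$.
\end{thm}

Finiteness is not restored by also bounding the genus, fixing the cusp shape, or counting up to commensurability.

\begin{cor}\label{cor:invariants}
For $|n|$ large, the knots $K_n$ of Theorem \ref{thm:main} can be taken to have bounded genus and the same cusp shape $2\sqrt{-3}$ as the figure-8 knot. Their complements lie in infinitely many commensurability classes.
\end{cor}

We do not estimate the volume of $L$, and we do not bound the number of strands of $K$ that each $U_j$ encircles. In particular, we make no claim about the conjecture in \cite{HMW} on the number of crossings in a twist region. Our construction also twists along several circles at once, which leaves the following open.

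\begin{question}
Does Theorem \ref{thm:main} hold with $r=1$?
\end{question}

\subsection{Orbifold structure results}
Let $K_8$ be the figure-8 knot. Its complement has a 12-fold irregular cover $p:\Sph^3\setminus K_8\to\orb$ onto a Bianchi orbifold with one rigid cusp. The results above rest on the following property of this cover.

\begin{thm}\label{thm:unlink}
For every $k\ge1$ there is a link $c=c_1\sqcup\dots\sqcup c_k$ in the non-singular part of $\orb$ such that each $c_i$ represents a loxodromic element of $\pi_1(\orb)$, and $p^{-1}(c)$ is a $12k$-component unlink in $\Sph^3$.
\end{thm}

The crossing disk gives a simple closed curve in $\orb$ with one lift that bounds a disk in $\Sph^3$. An iterated commutator of twelve copies of this curve, one for each sheet, then has all of its lifts trivial. This use of commutators is the classical way of producing Brunnian links; see Milnor \cite{Mil54}. The principle that a rigid cusp in a quotient holds a cusp shape fixed under Dehn filling is due to Neumann and Reid \cite{NR93}.

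\subsection{Paper Organization}
Section \ref{sec:background} collects the results we use on orbifolds and on the figure-8 knot. In Section \ref{sec:disk} we construct the crossing disk, and in Section \ref{sec:unlink} we prove Theorem \ref{thm:unlink}. In Section \ref{sec:filling} we extract a hyperbolic piece from the complement of $c$, find filling slopes compatible with the cover, and prove Theorems \ref{thm:main} and \ref{thm:order_type} and Corollary \ref{cor:invariants}.

\section{Background}\label{sec:background}

All manifolds and orbifolds are orientable, and $\pi_1$ denotes the orbifold fundamental group. We refer to \cite{BMP03} for the topology of 3-orbifolds.

\subsection{Rigid cusps and geometric pieces}
A closed Euclidean 2-orbifold is a torus, a pillowcase $\Sph^2(2,2,2,2)$, or one of the turnovers $\Sph^2(3,3,3)$, $\Sph^2(2,4,4)$, $\Sph^2(2,3,6)$. A cusp is \define{rigid} if its cross section is a turnover.

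\begin{thm}[{\cite[Proposition 9.1]{NR92}}]\label{thm:NR}
A hyperbolic knot complement has hidden symmetries if and only if it covers an orbifold with a rigid cusp.
\end{thm}

We use the toric splitting of Bonahon and Siebenmann together with the orbifold theorem, in the following form.

\begin{thm}[\cite{BS87,BLP05,BMP03}]\label{thm:JSJ}
Let $\orbQ$ be a compact irreducible 3-orbifold whose boundary is non-empty, incompressible, and Euclidean. There is a finite family of disjoint incompressible Euclidean 2-suborbifolds, none boundary parallel, that cuts $\orbQ$ into pieces which are Seifert fibered, Euclidean, or have finite volume hyperbolic interior. These 2-suborbifolds, the components of $\del\orbQ$, and the pieces are all $\pi_1$-injective in $\orbQ$.
\end{thm}

\subsection{Orbifold Dehn filling}\label{sub:filling}
Let $T$ be a torus or pillowcase in the boundary of an orbifold $X$, and let $\Lambda(T)\le\pi_1(T)$ be the translation subgroup. For non-zero $s\in\Lambda(T)$, regard the cylinder $\RR^2/\langle s\rangle$ as the boundary of $D^2\times\RR$. The action of $\pi_1(T)/\langle s\rangle$ extends to $D^2\times\RR$, and attaching the quotient to $T$ is called \define{filling along $s$}. We write $s=\infty$ when $T$ is left unfilled.

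Suppose $\wt X\to X$ is a finite manifold cover. Conjugation in $\pi_1(T)$ acts on $\Lambda(T)$ by $\pm1$, so each torus $\wt T$ over $T$ gives a well-defined subgroup $\pi_1(\wt T)\le\Lambda(T)$. If $s$ is a primitive element of this subgroup, then the quotient of $D^2\times\RR$ by $\pi_1(\wt T)/\langle s\rangle\cong\ZZ$ is a solid torus with meridian $s$. This proves:

\begin{lem}\label{lem:extend}
If $s$ is a primitive element of $\pi_1(\wt T)$ for every $\wt T$ over $T$, then the manifold obtained by filling each such $\wt T$ along $s$ covers the orbifold obtained by filling $T$ along $s$.
\end{lem}

\begin{thm}[\cite{Thu78,DM94}]\label{thm:dehn}
Let $X$ have finite volume hyperbolic interior, and let $T_1,\dots,T_h$ be non-rigid boundary components. If each $s_j\in\Lambda(T_j)\cup\{\infty\}$ avoids a certain finite subset of $\Lambda(T_j)$, then the filling $X(s_1,\dots,s_h)$ is hyperbolic of finite volume. The volume varies continuously as any of the $s_j$ tend to $\infty$, and strictly decreases when an unfilled cusp is filled.
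\end{thm}

\subsection{The figure-8 knot complement}\label{sub:fig8}
Let $\zeta=e^{2\pi i/3}$, $\Gamma=\PSL_2(\ZZ[\zeta])$, and $\orb=\HH^3/\Gamma$, with singular set $\Sigma$. We use upper half-space coordinates $(z,t)\in\CC\times\RR_{>0}$. The orbifold $\orb$ has one cusp. The stabilizer of $\infty$ consists of the maps $z\mapsto\zeta^jz+x$ with $x\in\ZZ[\zeta]$, so the cusp has cross section $\Sph^2(3,3,3)$.

Riley \cite{Ril75} showed that $M=\Sph^3\setminus K_8$ is $\HH^3/\Gamma_8$, where $\Gamma_8$ is the index 12 subgroup of $\Gamma$ generated by the meridians
$$
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\-\zeta&1\end{pmatrix}.
$$
Let $p:M\to\orb$ be the covering map. Let $\Gamma_0$ be the intersection of the conjugates of $\Gamma_8$ in $\Gamma$, a torsion-free normal subgroup of finite index $q$.

Let $e$ be the geodesic from $0$ to $\infty$. Its $\Gamma$-translates are the edges of a tessellation by regular ideal tetrahedra, and those ending at $\infty$ are the vertical lines over $\ZZ[\zeta]$. The stabilizer of $e$ has order 6 and is generated by $z\mapsto\zeta z$ and the involution
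$$
\iota(z)=-\zeta^2/z .
$$
A direct calculation gives $\iota a\iota=b$.

\section{Crossing disks and order 3 symmetries}\label{sec:disk}

In this section we find a crossing disk for $K_8$ whose boundary embeds in $\orb$. The disk itself does not embed, but its image stays out of a suborbifold that carries all of $\pi_1(\orb)$.

\begin{prop}\label{prop:disk}
There are a compact suborbifold $V\subset\orb$ and a simple closed curve $\gamma\subset\del V\setminus\Sigma$ such that:
\begin{enumerate}
\item the preimage of $\inte(V)\setminus\Sigma$ in $\HH^3$ is connected;
\item $\gamma$ represents an element of infinite order in $\Gamma$;
\item some component $\wt\gamma$ of $p^{-1}(\gamma)$ maps homeomorphically to $\gamma$, and bounds a properly embedded disk in $\Sph^3\setminus\inte p^{-1}(V)$.
\end{enumerate}
\end{prop}

\begin{proof}
The $\Gamma$-translates of the horoball $H_\infty=\{t\ge2\}$ are pairwise disjoint. Let $\tau$ be the part of a small metric neighborhood of $e$ that lies between $H_\infty$ and $\iota H_\infty$. We call the translates of $\tau$ \define{tubes}. We take the neighborhood so small that distinct tubes are disjoint and each tube meets the horoballs only in its two end disks. Let $Z$ be the union of the horoballs and tubes, and let $V$ be the image in $\orb$ of the closure of $\HH^3\setminus Z$. Removing disjoint horoballs, thin tubes, and a locally finite family of geodesics does not disconnect $\HH^3$, so (1) holds.

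We now draw a $\Gamma$-invariant system of disjoint curves on $\del Z$. On $\del H_\infty$, take the Euclidean segments from $x$ to $x+\zeta^j$, for $x\in\ZZ[\zeta]$ and $j\in\{0,1,2\}$, oriented in this direction. They lie along three families of parallel lines. Remove from them the parts inside the end disks of tubes. The resulting family of disjoint oriented arcs is preserved by the stabilizer of $\infty$. We call these arcs and all of their $\Gamma$-translates \define{segments}. Thus $\Gamma$ preserves the orientations of segments.

On $\tau\cong D^2\times[-1,1]$, use the angle $\theta=\arg z$ and a rotation-invariant height $s$, with $s=1$ on $\del H_\infty$ and $s\circ\iota=-s$. Then
$$
\iota(\theta,s)=(\tfrac{\pi}{3}-\theta,\,-s).
$$
Six segments end on each rim $s=\pm1$ of the tube, at the angles in $\frac{\pi}{3}\ZZ$. Join them along the side of $\tau$ by the six disjoint helices
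$$
h_\phi=\{\theta=\phi+(1-s)\tfrac{\pi}{6}\},\qquad \phi\in\tfrac{\pi}{3}\ZZ/2\pi\ZZ .
$$
The rotation $z\mapsto\zeta z$ takes $h_\phi$ to $h_{\phi+2\pi/3}$, and $\iota$ takes $h_\phi$ to $h_{-\phi}$. So the helices can be transported to every tube by $\Gamma$. The union of all segments and helices is a $\Gamma$-invariant 1-submanifold $\mathcal C\subset\del Z$.

Let $\sigma$ be the segment on $\del H_\infty$ from $0$ to $1$. The tube $\tau$ embeds in $M$, because its stabilizer is finite. Since $a\in\Gamma_8$, the image of $\sigma$ in $M$ runs from the point $(\theta,s)=(0,1)$ on $\tau$ to the point $(\pi,1)$. Since $\iota a\iota=b\in\Gamma_8$, the image of $\iota\sigma$ runs from $(\frac{\pi}{3},-1)$ to $(\frac{4\pi}{3},-1)$. The helix $h_0$ joins the two initial points, and $h_\pi$ joins the two terminal points. These four arcs therefore form a component $\delta$ of the image of $\mathcal C$ in $M$. The curve $\delta$ traverses $\sigma$ forward and $\iota\sigma$ backward. It represents $ab^{-1}$, which has trace $2+\zeta$ and hence infinite order.

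The helicoid $\{\theta\equiv(1-s)\frac{\pi}{6}\bmod\pi\}$ is a band in $\tau$ with sides $h_0$ and $h_\pi$. Its ends are diameters of the end disks, and they complete $\sigma$ and $\iota\sigma$ to two Euclidean geodesic meridians on the cusp torus. Each of these meridians passes through just one end disk, and the two end disks are different, so the meridians are disjoint. Cap them off with meridian disks of the solid torus neighborhood of $K_8$. The union of these two disks and the band is a disk in $\Sph^3\setminus\inte p^{-1}(V)$ with boundary $\delta$.

Finally, take a thin $\Gamma$-invariant neighborhood of $\mathcal C$ in $\del Z$ whose boundary $\mathcal C'$ contains no fixed point of a non-trivial element. The images of $\mathcal C'$ in $M$ and in $\orb$ are closed 1-manifolds, and $p$ restricts to a covering map between them. Let $\wt\gamma$ be one of the two components adjacent to $\delta$, and let $\gamma=p(\wt\gamma)$. Since $\wt\gamma$ is parallel to $\delta$, it bounds a disk as in (3).

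It remains to compute the degree of $\wt\gamma\to\gamma$. The curve $\wt\gamma$ runs alongside exactly two segments. Because $\delta$ traverses one forward and the other backward, $\wt\gamma$ passes to the left of one and to the right of the other. The group $\Gamma$ preserves the orientation of $\del Z$ and of the segments, so it never identifies a left side with a right side. Hence a point of $\wt\gamma$ beside the middle of $\sigma$ is the only point of $\wt\gamma$ in its fiber, and the degree is one. This proves (2) and (3).
\end{proof}

\section{Links that lift to unlinks}\label{sec:unlink}

In this section we prove the following sharper form of Theorem \ref{thm:unlink}.

\begin{thm}\label{thm:unlink_sharp}
For every $k\ge1$ there is a link $c=c_1\sqcup\dots\sqcup c_k$ in $\inte(V)\setminus\Sigma$ such that:
\begin{enumerate}
\item $p^{-1}(c)$ is a $12k$-component unlink in $\Sph^3$;
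\item each $c_i$ represents a loxodromic element $g_i\in[\Gamma_0,\Gamma_0]$ whose axis has infinite cyclic stabilizer in $\Gamma$;
\item the axes of $g_1,\dots,g_k$ are pairwise inequivalent under $\Gamma$.
\end{enumerate}
\end{thm}

The link will lie in a thickened surface in $V$ that has twelve disjoint lifts. In each lift, a different boundary component can be capped off by a disk in $\Sph^3$.

\subsection{A surface with twelve capped lifts}

\begin{lem}\label{lem:surface}
There is a compact connected orientable surface $F\subset\inte(V)\setminus\Sigma$, with distinguished boundary components $y_1,\dots,y_{12}$ and at least one other, such that:
\begin{enumerate}
\item the homomorphism $\rho:\pi_1(F)\to\Gamma$ has image $\Gamma_0$, and $\rho(y_j)\ne1$ for all $j$;
\item the twelve lifts of $F$ to $M$ can be numbered $F_1,\dots,F_{12}$, and a disk $\Delta_j\subset\Sph^3$ attached to $F_j$ along its copy of $y_j$, so that the surfaces $\widehat F_j=F_j\cup\Delta_j$ are embedded and pairwise disjoint.
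\end{enumerate}
\end{lem}

\begin{proof}
Take twelve disjoint annuli $A_1,\dots,A_{12}\subset\del V$ parallel and close to $\gamma$. Thicken them into $V$ to obtain disjoint non-singular solid tori $S_j=A_j\times[0,\epsilon]$. By Proposition \ref{prop:disk}(3), each $S_j$ has a homeomorphic lift $\wt S_j$ next to $\wt\gamma$. Parallel copies of the disk bounded by $\wt\gamma$ give disjoint 2-handles in $\Sph^3\setminus\inte p^{-1}(V)$, one attached to each $\wt S_j$ along the lift of $A_j$. The union of $\wt S_j$ and its 2-handle is a ball $B_j$. These balls are pairwise disjoint, and $\wt S_j$ is the complement in $B_j$ of a neighborhood of the unknotted cocore arc $\kappa_j$.

In the interior of $B_j$, choose a $(q,1)$ torus knot winding $q$ times around $\kappa_j$, where $q=[\Gamma:\Gamma_0]$. It is unknotted, so it bounds a disk $D_j\subset\inte B_j$. Choose an arc $\beta_j$ from $\del D_j$ to $\del B_j$ that misses $\kappa_j$ and meets $D_j$ only at its initial point. After an isotopy pushing away from $\kappa_j$, we may assume that $\del D_j\cup\beta_j$ lies in $\wt S_j$ and misses the 2-handle. Write $D_j=C_j\cup\Delta_j$, where $C_j\subset\inte\wt S_j$ is a thin collar of $\del D_j$ and $\Delta_j$ is the remaining disk.

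Let $V'=\inte(V)\setminus(\Sigma\cup S_1\cup\dots\cup S_{12})$. We have only removed collars of annuli in $\del V$, so the preimage of $V'$ in $\HH^3$ is still connected. Hence $p^{-1}(V')$ is connected and $\pi_1(V')\to\Gamma$ is onto. Choose $x\in V'$, with preimages $x_1,\dots,x_{12}$. For each $j$, join $x_j$ to the endpoint of $\beta_j$ by a path through $p^{-1}(V')$, and project this path to $\orb$. Also choose finitely many loops in $V'$ at $x$ representing generators of $\Gamma_0$. By general position, these paths and loops may be taken embedded and disjoint away from $x$.

Form $F$ from a small disk at $x$, the annuli $p(C_j)$, thin bands that follow the projected paths and the arcs $p(\beta_j)$ to these annuli, and thin bands along the loops. Twist the last bands, if necessary, to make $F$ orientable. Let $y_j=p(\del\Delta_j)$. Then $\rho(y_j)$ is conjugate to $\gamma^{\pm q}$, so it is a non-trivial element of $\Gamma_0$. This gives (1).

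Since $\Gamma_0$ lies in every conjugate of $\Gamma_8$, the surface $F$ has twelve disjoint homeomorphic lifts. Let $F_j$ be the one through $x_j$. By the choice of paths, $F_j$ contains $C_j$. Because $\wt S_j\to S_j$ is a homeomorphism and the 2-handle misses $p^{-1}(\inte V)$, the ball $B_j$ meets $p^{-1}(F)$ only in $C_j$ and the band along $\beta_j$. Thus $\Delta_j$ meets $p^{-1}(F)$ only in $\del\Delta_j$. The $B_j$ are disjoint, so (2) follows.
\end{proof}

\subsection{Choosing the homotopy classes}
Let $N_j$ be the normal closure of $y_j$ in $\pi_1(F)$, and consider the iterated commutator subgroup
$$
N=[\,\cdots[[N_1,N_2],N_3],\dots,N_{12}]\ \le\ N_1\cap\dots\cap N_{12}.
$$
An element of $N$ becomes trivial when any one of the $y_j$ is capped off.

\begin{lem}\label{lem:words}
For every $k\ge1$ there are $w_1,\dots,w_k\in N$ such that the elements $g_i=\rho(w_i)$ satisfy (2) and (3) of Theorem \ref{thm:unlink_sharp}.
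\end{lem}

\begin{proof}
A prime $\ell\equiv7\pmod{12}$ splits in $\ZZ[\zeta]$, and $-1$ is not a square in $\FF_\ell$. Reduction modulo a prime over $\ell$ maps $\Gamma$ onto the non-abelian simple group $\PSL_2(\FF_\ell)$. Choose distinct such primes $\ell_0,\dots,\ell_k$, larger than $q$ and so large that every $\rho(y_j)$ has non-trivial image in every $G_i=\PSL_2(\FF_{\ell_i})$.

The image of $\Gamma_0$ in $G_i$ is normal of index at most $q$, so it is $G_i$. The image of each $N_j$ is then a non-trivial normal subgroup, so it too is $G_i$. Since $G_i$ is perfect, $N$ maps onto $G_i$. The $G_i$ are pairwise non-isomorphic simple groups, so $N$ maps onto their product.

For $1\le i\le k$, choose $w_i\in N$ whose image is a non-trivial unipotent in $G_i$ and has trace $0$ in $G_j$ for every $j\ne i$. Then $g_i\in[\Gamma_0,\Gamma_0]$. Its image in $G_0$ shows that its trace is not $\pm2$. Since $\Gamma_0$ is torsion-free, $g_i$ is loxodromic.

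Suppose $f\in\Gamma$ preserves the axis of $g_i$, so that $fg_if^{-1}=g_i^{\pm1}$. Choose a basis in which the image of $g_i$ in $G_i$ is upper triangular. The image of $f$ is then upper triangular, with diagonal entries $\alpha^{\pm1}$ satisfying $\alpha^2=\pm1$. As $-1$ is not a square, $\alpha=\pm1$. Thus every element preserving the axis of $g_i$ has trace $\pm2$ in $G_i$.

Non-trivial torsion elements of $\Gamma$ have trace $0$ or $\pm1$, so the stabilizer of the axis is torsion-free, and hence infinite cyclic. For $j\ne i$, every conjugate of $g_j$ has trace $0$ in $G_i$, so it does not preserve this axis.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unlink_sharp}}

\begin{proof}[Proof of Theorem \ref{thm:unlink_sharp}]
Thicken $F$ to $F\times[0,1]\subset\inte(V)\setminus\Sigma$, so thinly that its lifts extend to pairwise disjoint products $\widehat F_j\times[0,1]\subset\Sph^3$. Put the base point $*$ of $F$ on a boundary component other than the $y_j$. Choose disjoint closed intervals $I_1,\dots,I_k\subset(0,1)$. Represent the element $w_i$ of Lemma \ref{lem:words} by a smooth loop $\alpha_i:I_i\to F$ that meets $\del F$ only at its endpoints, and set
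$$
c_i=\{(\alpha_i(u),u):u\in I_i\}\ \cup\ (\{*\}\times I_i).
$$
This is a simple closed curve representing $g_i$, so (2) and (3) hold.

Consider the lift of $c_i$ to $F_j\times I_i$. Since $w_i\in N_j$, the loop $\alpha_i$ is null-homotopic in $\widehat F_j$. It is therefore homotopic, through loops meeting $\del\widehat F_j$ only at their endpoints, to a loop that runs in and out along a short arc at $*$. The graph of each intermediate loop is embedded, so this homotopy gives an isotopy within $\widehat F_j\times I_i$ from the lift of $c_i$ to the boundary of a disk. The $12k$ regions $\widehat F_j\times I_i$ are pairwise disjoint, so $p^{-1}(c)$ is an unlink.
\end{proof}

\section{Hidden symmetries and Dehn filling}\label{sec:filling}

Fix $k$ and a link $c$ as in Theorem \ref{thm:unlink_sharp}. We have not shown that $\orb\setminus c$ is hyperbolic, and we will not need to. Instead we pass to the geometric piece containing the rigid cusp, and show that it inherits the properties needed for filling.

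\subsection{The hyperbolic piece}
Let $\overline\orb$ be $\orb$ with the image of $\inte H_\infty$ removed, and let $\overline M=p^{-1}(\overline\orb)$. Write $n(\cdot)$ for an open tubular neighborhood, so that $\overline M=\Sph^3\setminus n(K_8)$. Let $\orbQ=\overline\orb\setminus n(c)$.

A spherical 2-suborbifold of $\orbQ$ bounds a finite quotient of a ball in $\overline\orb$. This quotient contains no $c_i$, because $g_i$ has infinite order. So $\orbQ$ is irreducible. Its boundary is incompressible, since an irreducible orbifold with a compressible Euclidean boundary component is a quotient of a solid torus and has connected boundary. Apply Theorem \ref{thm:JSJ}, and let $X\subset\orbQ$ be the piece containing the turnover $\del\overline\orb$.

\begin{lem}
The interior of $X$ is hyperbolic of finite volume.
\end{lem}

\begin{proof}
A Seifert fibered orbifold has no turnover in its boundary. Since $\orbQ$ has other boundary components, so does $X$. If $X$ were Euclidean, it would therefore be a product $\del\overline\orb\times[0,1]$. Its second boundary component would be a turnover, hence not a component of $\del n(c)$, and so would be a boundary parallel member of the splitting family. This is excluded by Theorem \ref{thm:JSJ}.
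\end{proof}

Every component of $\wt X=p^{-1}(X)$ contains the connected torus $\del\overline M$, so $\wt X$ is connected. Let
$$
Y=\wt X\cup n(K_8)\subset\Sph^3 .
$$
The boundary of $Y$ consists of tori, each of which separates $\Sph^3$. Hence each component $\wt W$ of the closure of $\Sph^3\setminus Y$ is bounded by a single torus $\wt T$. The pair $(\wt W,\wt T)$ covers a pair $(W,T)$, where $W$ is a component of the closure of $\overline\orb\setminus X$ and $T=\del W$. We call $\wt W$ and $\wt T$ \define{lifts} of $W$ and $T$.

\begin{lem}\label{lem:solid_tori}
$Y$ is a connected sum of solid tori.
\end{lem}

\begin{proof}
The unlink exterior $E=\Sph^3\setminus n(p^{-1}(c))$ has free fundamental group. It is obtained from $Y$ by attaching the manifolds $\wt W\cap E$, each along a single torus that is $\pi_1$-injective in it. (If $W$ is a neighborhood of some $c_i$, nothing is attached.) So a prime decomposition $Y=Y_1\#\cdots\#Y_r$ gives a decomposition $E=E_1\#\cdots\#E_r$, where $E_j$ is $Y_j$ with the corresponding manifolds attached.

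Since $Y\subset\Sph^3$, each $Y_j$ is irreducible and has non-empty boundary. If $Y_j$ is not a solid torus, then all of its boundary tori are incompressible. By van Kampen's theorem $\pi_1(E_j)$ then contains $\ZZ^2$, which is impossible in a free group.
\end{proof}

Thus each boundary torus $\wt T$ of $Y$ has a unique slope $\lambda_{\wt T}$ that bounds a disk in $Y$, and these disks can be chosen disjoint. Filling $Y$ along any slopes at distance one from the $\lambda_{\wt T}$ gives $\Sph^3$. We need to choose such slopes compatibly with $p$.

\begin{lem}\label{lem:types}
Each component $W$ of the closure of $\overline\orb\setminus X$ is of one of the following types:
\begin{enumerate}
\item[(a)] $W$ is a non-singular solid torus containing exactly one component of $c$;
\item[(b)] $W$ misses $c$, and each lift of $W$ is a non-trivial knot exterior contained in a ball in $\overline M$.
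\end{enumerate}
In particular, exactly $k$ components are of type (a).
\end{lem}

\begin{proof}
Let $\wt W$ be a lift of $W$. As $\overline M$ is irreducible and atoroidal, either $\wt T$ is boundary parallel, or $\wt W$ is a solid torus, or $\wt W$ lies in a ball in $\overline M$.

In the first case, $\wt X$ lies in the product region between $\wt T$ and $\del\overline M$. This region contains no lift of a $c_i$, since $g_i$ is loxodromic, so it lies in $p^{-1}(\orbQ)$. The injection of $\pi_1(\wt X)$ into $\pi_1(p^{-1}(\orbQ))$ then factors through $\ZZ^2$, contradicting hyperbolicity.

Suppose $W$ contains some $c_i$. Then $\wt W$ contains a curve essential in $\overline M$, so it is a solid torus. The image of $\pi_1(W)$ in $\Gamma$ is thus virtually cyclic and contains a conjugate of $g_i$, so it preserves the axis of that conjugate. By Theorem \ref{thm:unlink_sharp}(2) the image is torsion-free, and so $W$ has no singular points. An orientable manifold covered by a solid torus is a solid torus. By Theorem \ref{thm:unlink_sharp}(3), $W$ contains no other component of $c$.

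If $W$ misses $c$, then $\wt T$ is $\pi_1$-injective in $\wt W\subset p^{-1}(\orbQ)$. So $\wt W$ is not a solid torus, and (b) holds.
\end{proof}

\subsection{Compatible slopes}

\begin{prop}\label{prop:slopes}
Let $T\ne\del\overline\orb$ be a boundary component of $X$. Then $T$ is a torus or a pillowcase, and there are non-zero $m,\lambda\in\Lambda(T)$ such that for every lift $\wt T$:
\begin{enumerate}
\item $\{m,\lambda_{\wt T}\}$ is a basis of $\pi_1(\wt T)$;
\item $\lambda$ is an integer multiple of $\lambda_{\wt T}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T=\del W$, and suppose first that $W$ is of type (a). Let $m$ be the meridian of $W$. It is also the meridian of every lift $\wt W$. The slope $\lambda_{\wt T}$ bounds a disk in the complement of the solid torus $\wt W\subset\Sph^3$, so it is the preferred longitude, and (1) holds.

The underlying space of $\overline\orb\setminus\inte W$ is a compact 3-manifold bounded by a sphere and the torus $T$. So some essential curve $l\subset T$ is rationally null-homologous there. Lifting a rational 2-chain bounded by $l$ shows that $p^{-1}(l)$ is rationally null-homologous in $\Sph^3\setminus\inte p^{-1}(W)$. This manifold is an unlink exterior, and the kernel of the map from the first homology of its boundary is spanned by the $\lambda_{\wt T}$. Hence on each lift $\wt T$, the non-zero class of $p^{-1}(l)\cap\wt T$ is a multiple of $\lambda_{\wt T}$. It follows that all the $\lambda_{\wt T}$ are rational multiples of $l$ in $\Lambda(T)$. Any non-zero common multiple $\lambda$ satisfies (2).

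Now suppose $W$ is of type (b). A ball in $\overline M$ containing a lift $\wt W$ lifts homeomorphically to $\HH^3$. So the components of the preimage of $W$ in $\HH^3$ are compact knot exteriors, and $\Gamma$ permutes them transitively. Fix one of them, $W_0$. Let $m$ be the slope on $\del W_0$ that is null-homologous inside $W_0$, and let $\lambda$ be the slope that is null-homologous outside. These form a basis of $\pi_1(\del W_0)\le\pi_1(T)$.

The stabilizer of $W_0$ preserves both slopes, while a Euclidean rotation of order at least 3 preserves no slope. So $T$ is not a turnover. For any lift $\wt W$, an element of $\Gamma$ followed by the projection to $M$ gives a homeomorphism $W_0\to\wt W$ over $W$, which extends to an embedding of a ball containing $W_0$. This identifies $\pi_1(\del W_0)$ with $\pi_1(\wt T)$, and takes $\lambda$ to the slope that is null-homologous outside $\wt W$ in $\Sph^3$. That slope is $\lambda_{\wt T}$, so (1) and (2) hold.
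\end{proof}

\subsection{Proofs of the main results}
Let $T_1,\dots,T_h$ be the boundary components of $X$ other than $\del\overline\orb$. By Lemma \ref{lem:types}, $h\ge k$. Let $m_j,\lambda_j\in\Lambda(T_j)$ be given by Proposition \ref{prop:slopes}. For $\bn=(n_1,\dots,n_h)\in\ZZ^h$, let $X(\bn)$ be the orbifold obtained by filling each $T_j$ along $m_j+n_j\lambda_j$.

\begin{prop}\label{prop:family}
For every $\bn$, the orbifold $X(\bn)$ is covered with degree 12 by the exterior of a knot $K_\bn\subset\Sph^3$. If every $|n_j|$ is sufficiently large, then $\Sph^3\setminus K_\bn$ is hyperbolic and has hidden symmetries.
\end{prop}

\begin{proof}
On each lift $\wt T$ of $T_j$, the element $m_j+n_j\lambda_j$ forms a basis of $\pi_1(\wt T)$ with $\lambda_{\wt T}$. By Lemma \ref{lem:solid_tori}, filling $Y$ along these slopes gives $\Sph^3$. So the same filling of $\wt X$ is the exterior of a knot $K_\bn$, and it covers $X(\bn)$ by Lemma \ref{lem:extend}. For large $|n_j|$, Theorem \ref{thm:dehn} shows that $X(\bn)$ is hyperbolic. Its cusp has cross section $\Sph^2(3,3,3)$, so Theorem \ref{thm:NR} applies.
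\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The filling with $\bn=(0,\dots,0)$ identifies $\wt X$ with the exterior of a hyperbolic link $L=K\sqcup U_1\sqcup\dots\sqcup U_r$ in $\Sph^3$, where the $U_i$ are the cores of the filling solid tori. By Lemma \ref{lem:solid_tori} they form an unlink. If $U_i$ corresponds to a lift $\wt T$ of $T_j$, then its meridian is $m_j$ and its longitude is $\lambda_{\wt T}$. Write $\lambda_j=d_i\lambda_{\wt T}$. Filling along $m_j+n\lambda_j$ is then $\frac{1}{nd_i}$ surgery on $U_i$. Thus $K_n=K_{(n,\dots,n)}$, and the theorem follows from Proposition \ref{prop:family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order_type}]
Let $\mathcal V$ be the set of volumes in the statement. It is a subset of a well-ordered set of type $\omega^\omega$, so it suffices to show that its type is at least $\omega^k$ for every $k$.

Let each $n_j$ be a large integer or $\infty$, the latter meaning that $T_j$ is unfilled, and put $v(\bn)=12\,vol(X(\bn))$. If all entries are finite, then $v(\bn)\in\mathcal V$ by Proposition \ref{prop:family}. By Theorem \ref{thm:dehn}, a value $v(\bn)$ with $i\ge1$ infinite entries is the limit of a strictly increasing sequence of values with $i-1$ infinite entries. By induction on $i$, every interval $(v(\bn)-\epsilon,v(\bn))$ meets $\mathcal V$ in a set of order type at least $\omega^i$. Taking $i=h\ge k$ completes the proof.
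\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:invariants}]
We first show that the map $H_1(\wt X)\to H_1(\overline M)\cong\ZZ$ vanishes on every lift $\wt T$. For type (b), this holds because $\wt T$ lies in a ball. For type (a), the solid torus $\wt W$ contains a lift of some $c_i$ with non-zero winding number. That lift is null-homologous in $\overline M$, since every $\Gamma$-conjugate of $g_i$ lies in $[\Gamma_0,\Gamma_0]$. So the core of $\wt W$ is null-homologous too.

It follows that this map is linking number with $K$, that $K$ has linking number zero with each $U_i$, and that $K$ and $K_8$ have the same longitude on $\del\overline M$. So $K$ has a Seifert surface disjoint from the $U_i$. This is a Seifert surface for every $K_n$. The genus of $K_n$ is therefore bounded, and the meridian and longitude of $K_n$ are the same curves on $\del\overline M$ as those of $K_8$.

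The Euclidean structure on the cusp of $\Sph^3\setminus K_n$ is pulled back under the fixed cover $\del\overline M\to\Sph^2(3,3,3)$, and the turnover has only one Euclidean structure up to scale and isotopy. Hence the cusp shape of $K_n$ is that of $K_8$, namely $2\sqrt{-3}$.

Finally, the figure-8 knot is the only arithmetic knot \cite{Rei91}, and all manifolds in a non-arithmetic commensurability class cover a single orbifold \cite{Mar91}. That orbifold has only finitely many covers of bounded degree. So each commensurability class contains only finitely many of the infinitely many manifolds $\Sph^3\setminus K_n$.
\end{proof}

\end{document}
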